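\documentclass[a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\jp}[1]{\langle#1\rangle}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}

\title{Failure of the Energy Bound and Density of Global Smooth Solutions\\ for the 3D Incompressible Navier--Stokes Equation in $H^{-\alpha}$, $\alpha>1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that for every $\alpha>1/2$, classical solutions of the unforced Navier--Stokes equation on $\T^3$ can start arbitrarily close in $H^{-\alpha}$ to any given datum and arrive, in an arbitrarily short time, arbitrarily close to any given smooth field. Hence the data with global smooth solutions are dense in $H^{-\alpha}$, and the $H^{-\alpha}$ norm of the data gives no bound on the energy at any positive time. For a generic datum, the Leray solutions issued from its frequency truncations have unbounded energy and accumulate at every global smooth solution. For randomized data their energy is almost surely bounded when $\alpha<1$. So for $1/2<\alpha<1$ the randomization introduced by Nahmod, Pavlovi\'c and Staffilani is necessary for Leray's method. The proof constructs an inverse energy cascade at large Reynolds number.
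\end{abstract}

\section{Introduction}
Consider the incompressible Navier--Stokes equations on the torus $\T^3=(\mathbb{R}/2\pi\Z)^3$,
\begin{equation}\label{NS}
\begin{cases}
\partial_tu=\Delta u-\PP\nabla\cdot(u\otimes u),\\
\nabla\cdot u=0,\\
u(x,0)=f(x),
\end{cases}
\end{equation}
where $\PP$ is the Leray projection.

The global weak solutions of Leray \cite{LER} and Hopf \cite{HOP} are limits of approximate solutions whose energy is bounded by that of $f\in L^2$. Nahmod, Pavlovi\'c and Staffilani \cite{NPS} carried this method to randomized data in $H^{-\alpha}$ for $0<\alpha<1/4$, and Wang and Wang \cite{WW} reached $\alpha\le1/2$. In these theorems the energy is infinite at $t=0$ but bounded for $t\ge\delta>0$. The heat equation has this property for all data in $H^{-\alpha}$, so one asks whether the randomization is needed. Does the $H^{-\alpha}$ norm of $f$ control the energy of $u$ at positive times? We show that it does not for any $\alpha>1/2$. In fact an $H^{-\alpha}$ neighborhood of the data places no restriction on the later flow.

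We first describe the related work. The randomization goes back to Burq and Tzvetkov \cite{BT}. Deng and Cui \cite{DC} and Zhang and Fang \cite{ZF} proved almost sure local well-posedness of \eqref{NS} for all $\alpha<1$. For wave equations, Sun and Tzvetkov \cite{ST} showed that almost sure well-posedness coexists with a dense set of data whose regularized solutions diverge. For \eqref{NS}, the norm inflation results of Bourgain and Pavlovi\'c \cite{BP} and Luo \cite{LUO} give growth of a norm at a very short time. They do not show that the energy survives the viscosity.

Lasting effects of small scales on large scales were obtained more recently. Coiculescu and Palasek \cite{CP} proved non-uniqueness in $BMO^{-1}$, and Palasek \cite{PAL} proved arbitrary norm growth from data bounded in that space. Cheskidov, Dai and Palasek \cite{CDP} constructed a complete inverse cascade, and Cheskidov and Hou \cite{CH} constructed solutions which are smooth for all $t>0$ from arbitrary distributions. Constructions of this kind rely on the Reynolds stress of decaying waves, which has a natural barrier at $\alpha=1$. A wave of frequency $\lambda$ decays in time $\lambda^{-2}$. To change the large scales by a unit amount it needs an $L^2$ norm of order $\lambda$, and then it is large in $H^{-\alpha}$ for every $\alpha<1$. To our knowledge, the results below were not known for any $\alpha<1$.

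We fix some notation. The torus carries the normalized measure, so $\norm{f}_{L^2}=\|\widehat f\|_{l^2}$. Velocity fields are divergence-free and have mean zero, and $H^s$ denotes the Sobolev space of such real fields. The frequencies of a function are the points in the support of its Fourier transform. For dyadic $N$, $P_{\le N}$ is the usual smooth Fourier truncation, equal to the identity on frequencies $|k|\le N$.

Our main result is the following.

\begin{Theorem}\label{thm1}
Let $\alpha>1/2$, $f\in H^{-\alpha}$, and let $g$ be a smooth velocity field. For every $s\ge3$ and $\varepsilon>0$ there are a trigonometric polynomial $u_0$ and a time $\tau\in(0,\varepsilon)$ such that the solution $u$ of \eqref{NS} with data $u_0$ is smooth on $[0,\tau]$ and
$$
\norm{u_0-f}_{H^{-\alpha}}<\varepsilon,\qquad \norm{u(\tau)-g}_{H^s}<\varepsilon .
$$
\end{Theorem}

\begin{Theorem}\label{thm2}
Let $\alpha>1/2$.
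\begin{enumerate}
\item[(i)] The smooth data for which \eqref{NS} has a global smooth solution are dense in $H^{-\alpha}$.
\item[(ii)] For all $\varepsilon,T,M>0$ there is a global smooth solution with $\norm{u(0)}_{H^{-\alpha}}<\varepsilon$ and $\norm{u(T)}_{L^2}>M$.
\item[(iii)] For all $f$ in a dense $G_\delta$ subset of $H^{-\alpha}$ the following holds. Let $u_N$ be any Leray--Hopf solutions with data $P_{\le N}f$. Then every global smooth solution of \eqref{NS} is the limit of a subsequence of $(u_N)$ in $C([\delta,T],H^3)$ for all $0<\delta<T$. In particular,
$$
\liminf_{N\to\infty}\norm{u_N(t)}_{L^2}=0,\qquad \limsup_{N\to\infty}\norm{u_N(t)}_{L^2}=\infty\qquad\text{for every }t>0 .
$$
\end{enumerate}
\end{Theorem}

For $\alpha<1$ and randomized data, $\sup_N\norm{u_N(t)}_{L^2}$ is almost surely finite; see Remark \ref{rem:random}. So for $1/2<\alpha<1$, Leray's method succeeds for almost all data and fails for generic data. Theorem \ref{thm1} is false for $\alpha=0$ by the energy inequality. We do not decide the range $0<\alpha\le1/2$, and we treat only the periodic case.

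To prove Theorem \ref{thm1} we use thin parallel jets of width about $\lambda^{-1}$, similar to the Mikado flows of \cite{DS}. As in \cite{CP,CDP}, their stress moves the large scales. The new point is to hide the jets from the $H^{-\alpha}$ norm. At $t=0$ their velocity oscillates at a frequency close to $\lambda^2$, so their norm is about $\lambda^{1-2\alpha}$. A planar flow made of finitely many alternating shears, concentrated on the jets, removes this oscillation one scale at a time and preserves a fixed fraction of the energy. Related transport of passive scalars appears in \cite{AV,CL,LUO}. Here the shears must solve the unforced equation at a large Reynolds number, where they are unstable. We control them with a Fourier weight which measures the distance of a frequency from a lacunary set. This estimate builds on the space of Lei and Lin \cite{LL} and on the decreasing radius of analyticity used by Chemin, Gallagher and Paicu \cite{CGP}.

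The paper is arranged as follows. Section 2 introduces the norms and estimates the interaction of two Fourier modes. Section 3 proves the a priori estimate, and at its end we deduce both theorems from Proposition \ref{prop:jet}. Section 4 constructs the cascade and proves that proposition.

\section{Interaction effects}
It suffices to treat $1/2<\alpha<1$ in Theorem \ref{thm1}. Fix an integer $J$ with
\begin{equation}\label{J}
(2\alpha-1)J>1201 .
\end{equation}
No attempt is made to optimize the numerical exponents. The large parameter is a multiple $L$ of $5$. Constants may depend on $J$ but never on $L$.

Let $e_1,e_2,e_3$ be an orthonormal basis with $5e_1,5e_2\in\Z^3$. Components refer to this basis. We write $z_h=(z_1,z_2)$, $z_h^\perp=(-z_2,z_1)$ and $\nabla^\perp=(-\partial_2,\partial_1,0)$. Put
$$
\Lambda=L^{1200},\qquad \Gamma=\Lambda(\Z e_1+\Z e_2)\subset\Z^3,\qquad d(k)=\operatorname{dist}(k,\Gamma)\ge|k_3|,
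$$
$$
\lambda_0=L^J,\qquad \lambda_j=L^{J+50+j}\quad(1\le j\le J),\qquad \lambda_{J+1}=\lambda_{J+2}=\infty,
$$
with the convention $\infty\Z=\{0\}$. Let $k_{[j]}=k_1$ for odd $j$ and $k_{[j]}=k_2$ for even $j$.

We work in two settings. Each consists of a Reynolds number $\gamma$, a lowest active frequency $\mu$, a cell size $\nu$, an axial speed $\Theta$ and a weight $\cN$.

\smallskip
\noindent\textbf{Setting I.} $\gamma=L$, $\ \nu=\lambda_0$, $\ \mu=L^2\nu$, $\ \Theta=\mu^2\Lambda^{-2/3}$, and
$$
\cN(k)=1+d(k)+\sum_{j=0}^J\lambda_j^{-1}\operatorname{dist}(k_{[j]},\lambda_{j+2}\Z).
$$
\noindent\textbf{Setting II.} $\gamma=1$, $\mu$ is a power of $L$ with $\Lambda/L\le\mu\le L^{J+1}$, and
$$
\nu=\max\{\mu,\Lambda\},\qquad \Theta=L^{10}\mu^2/\Lambda,\qquad \cN(k)=1+d(k).
$$

In both settings $\cN$ is subadditive, $\cN(k)\ge1+|k_3|$, and
\begin{equation}\label{par}
\gamma^2\le\mu\le L^2\nu,\qquad \gamma^2\le\Theta\le\mu^2\Lambda^{-2/3},\qquad \gamma\Theta\le\mu^2 .
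\end{equation}
We write $\jp k=\mu+|k|$. For two frequencies $k',k''$ we put $\cN'=\cN(k')$, $\cN''=\cN(k'')$ and
$$
\cR=\cN'\jp{k''}^2+\cN''\jp{k'}^2 .
$$
The first lemma says that frequencies of moderate weight are either nearly parallel or very different in size.

\begin{Lemma}\label{lem:align}
In both settings, for all $k,k',k''\in\Z^3$,
\begin{equation}\label{align}
\gamma|k_h'\times k_h''|\le4\cR,\qquad \gamma^2|k_1k_2|\le2\cN(k)|k_h|(\gamma|k_h|+\mu).
\end{equation}
\end{Lemma}
\begin{proof}
We claim that
\begin{equation}\label{alt}
\gamma|k_1'|\le2\cN'|k_2''|\qquad\text{or}\qquad \gamma|k_2''|\le2\cN''(|k_1'|+\mu/\gamma).
\end{equation}
This is clear if $\gamma=1$. In Setting I, let $i\ge1$ be the least odd integer with $|k_1'|\le\lambda_{i+2}/2$. Then $|k_1'|\le\cN'\lambda_i$, and $|k_1'|>\lambda_i/2$ if $i\ge3$. Let $j\ge0$ be the least even integer with $|k_2''|\le\lambda_{j+2}/2$. Then $|k_2''|\le\cN''\lambda_j$, and $|k_2''|>\lambda_j/2$ if $j\ge2$.

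If $i<j$, then $L|k_1'|\le\cN'\lambda_j\le2\cN'|k_2''|$. If $j<i$ and $i\ge3$, then $L|k_2''|\le\cN''\lambda_i\le2\cN''|k_1'|$. If $j=0$ and $i=1$, then $L|k_2''|\le\cN''\mu/L$. This proves \eqref{alt}.

By \eqref{alt}, $\gamma|k_1'k_2''|\le2\cR$, and by symmetry $\gamma|k_1''k_2'|\le2\cR$. This gives the first inequality in \eqref{align}. The second follows from \eqref{alt} with $k'=k''=k$.
\end{proof}

In Fourier variables, \eqref{NS} reads
\begin{equation}\label{FNS}
\partial_t\widehat u(k)+|k|^2\widehat u(k)=-i\sum_{k'+k''=k}B(\widehat u(k'),\widehat u(k'')),\qquad
B(z',z'')=(z'\cdot k)\Big(z''-\frac{(z''\cdot k)k}{|k|^2}\Big)
\end{equation}
for $k\ne0$. We measure the coefficient at frequency $k$ with the following norm on $\C^3$:
$$
|z|_k=\min\Big\{\frac{|\psi|}{\gamma}+\frac{|y|}{\jp k}:\ z_h=\psi k_h^\perp+y\Big\}+\frac{|z_3|}{\Theta}.
$$
Thus $|z_h|\le\gamma\jp k|z|_k$ and $|z_3|\le\Theta|z|_k$. If $z\cdot k=0$, then also $|k_3z_3|=|k_h\cdot y|\le\jp k^2|z|_k$. Define $h(0)=0$ and
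$$
h(k)=\min\Big\{\frac{\Theta^2}{\mu^3},\frac{\Theta}{\mu|k|}\Big\}\qquad(k\neq0).
$$
The point of the next lemma is that the large numbers $\gamma$ and $\Theta$ cost only one power of $\cN$.

\begin{Lemma}\label{lem:B}
Let $k=k'+k''\ne0$ and $z'\cdot k'=z''\cdot k''=0$. Then
$$
|B(z',z'')|_k\le C(1+h(k))\,\cR\,|z'|_{k'}|z''|_{k''}.
$$
If $k_3=0$, the factor $1+h(k)$ can be omitted.
\end{Lemma}
\begin{proof}
Assume $|z'|_{k'}=|z''|_{k''}=1$. Write $z_h'=\psi'k_h'^\perp+y'$ with $|\psi'|\le\gamma$ and $|y'|\le\jp{k'}$, and decompose $z''$ in the same way. Let $m$ and $M$ be the smaller and the larger of $\jp{k'},\jp{k''}$. Then $m\ge\mu$ and
\begin{equation}\label{mM}
\cR\ge M^2,\qquad \cR\ge(\cN'+\cN'')m^2\ge|k_3|m^2,\qquad M\le m+|k|\le m\jp k/\mu .
\end{equation}

\emph{The axial component.} By \eqref{align} and $\Theta\le\mu^2$,
$$
|z'\cdot k|=|z'\cdot k''|\le\gamma|k_h'\times k_h''|+M^2+\Theta|k_3''|\le6\cR .
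$$
The same bound holds for $|z''\cdot k|$. Hence $|(z'\cdot k)z_3''|\le6\cR\Theta$.

The other term of $B_3$ is $-(z'\cdot k)(z''\cdot k)k_3/|k|^2$. It is symmetric, so we may assume $\jp{k''}=m$. The part $z_3''k_3$ of $z''\cdot k$ contributes at most $6\cR\Theta$. For the part $z_h''\cdot k_h$ we use
$$
|z'\cdot k|\le(2\gamma m+\Theta)|k| .
$$
If $|k|\le m$, this follows from $M\le2m$. If $|k|>m$, it follows from $z'\cdot k=z'\cdot k''$ and $M\le2|k|$. So this part contributes at most $(2\gamma m+\Theta)\gamma m|k_3|\le3\Theta m^2|k_3|\le3\Theta\cR$. Therefore $|B_3|\le C\cR\Theta$.

\emph{The planar interaction.} Let
$$
B^0=\frac{(z_h'\cdot k_h)(z_h''\cdot k_h^\perp)}{|k_h|^2}\,k_h^\perp ,
$$
with $B^0=0$ if $k_h=0$. We claim that $|B^0|\le C\cR(\gamma|k_h|+\mu)$. Since $B^0$ is parallel to $k_h^\perp$, this gives $|B^0|_k\le C\cR$. The terms containing $y'$ or $y''$ are bounded by $3\gamma M^2|k_h|$. The remaining term is bounded by
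$$
I=\gamma^2\,|k_h''\times k_h|\,|k_h''\cdot k_h|\,/\,|k_h| .
$$
If $|k_h''|\le2|k_h|$, then $I\le8\cR\gamma|k_h|$ by \eqref{align}. Otherwise $|k_h''|\le2|k_h'|$, so $|k_h''|\le2m$. We use the identity
$$
(k_h''\times k_h)(k_h''\cdot k_h)=k_1k_2(k_1''^2-k_2''^2)+k_1''k_2''(k_2^2-k_1^2)
$$
and apply the second inequality in \eqref{align} to $k$ and to $k''$. This gives
$$
I\le2\cN(k)|k_h''|^2(\gamma|k_h|+\mu)+2\cN''|k_h''||k_h|(\gamma|k_h''|+\mu)\le C(\cN'+\cN'')m^2(\gamma|k_h|+\mu),
$$
and the claim follows from \eqref{mM}.

\emph{The rest of the horizontal component.} For $k_h\ne0$,
$$
B_h-B^0=z_3'k_3\frac{(z_h''\cdot k_h^\perp)k_h^\perp}{|k_h|^2}
+(z'\cdot k)\Big(\frac{k_3^2\,(z_h''\cdot k_h)}{|k|^2|k_h|^2}-\frac{k_3z_3''}{|k|^2}\Big)k_h,
$$
while $B_h=z_3'k_3z_h''$ for $k_h=0$. In both cases
$$
|B_h-B^0|\le C|k_3|\big(|z_h'||z_h''|+|z_h'||z_3''|+|z_3'||z_h''|\big)+D,\qquad D=\frac{k_3^2|z_3'||z_3''|}{|k|}.
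$$
By \eqref{par}, each product in the bracket is at most $\mu mM$. By \eqref{mM}, $|k_3|\mu mM\le\cR\jp k$.

We estimate $D$ in two ways. First, $D\le|k_3|\Theta^2\le\cR\jp k\Theta^2/\mu^3$. Second, incompressibility gives
$$
|k_3||z_3'||z_3''|\le\Theta\big(|k_3'z_3'|+|k_3''z_3''|\big)\le2\Theta M^2\le4\Theta(m^2+|k|^2).
$$
Since $\Theta|k_3|\le\cR$, this yields $D\le4\cR(\Theta/|k|+|k|)$. Together, $D\le4\cR\jp k(1+h(k))$. Finally, $D=0$ if $k_3=0$.
\end{proof}

The factor $h$ is large at low frequencies. We compensate for it with a norm which takes into account that the jets are thin. A \emph{cell} is the intersection of a coset of $\Gamma$ in $\Z^3$ with a set
$$
\{k:\ i\nu\le k_1<(i+1)\nu,\ \ j\nu\le k_2<(j+1)\nu\},\qquad i,j\in\Z .
$$
The cells partition $\Z^3$, and each has $n^2$ points, where $n=\nu/\Lambda$. On a cell, $\cN$ and $\jp k$ vary by bounded factors. (If $\nu>\mu$, cells are single points.) Define
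$$
\norm{F}_{\cA}=n\sum_{Q\text{ cell}}\norm{F}_{l^2(Q)},\qquad\text{so that}\qquad \norm F_{l^1}\le\norm F_{\cA},\quad \norm F_{l^2}\le n^{-1}\norm F_{\cA}.
$$
A cell contains at most four points with $|k_h|<\Lambda$, and its other points satisfy
\begin{equation}\label{logsum}
\sum|k_h|^{-2}\le C\Lambda^{-2}\log L .
\end{equation}

\begin{Lemma}\label{lem:conv}
We have $\norm{(1+h)(F*G)}_{\cA}\le C\norm F_{\cA}\norm G_{\cA}$.
\end{Lemma}
\begin{proof}
By \eqref{logsum} and \eqref{par}, for every cell $Q$,
$$
\norm h_{l^2(Q)}\le C\Big(\frac{\Theta^2}{\mu^3}+\frac{\Theta\sqrt{\log L}}{\mu\Lambda}\Big)\le C\mu\Lambda^{-4/3}\le Cn .
$$
So $\norm{1+h}_{l^2(Q)}\le Cn$. Suppose that $F$ and $G$ are each supported in one cell. Then $F*G$ is supported in at most four cells and is bounded pointwise by $\norm F_{l^2}\norm G_{l^2}$. Hence $\norm{(1+h)(F*G)}_{\cA}\le Cn^2\norm F_{l^2}\norm G_{l^2}$. The general case follows by summing over pairs of cells.
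\end{proof}

\section{A Priori Estimates}
Fix one of the two settings and $\sigma\in(0,1]$. For a field $u$ on $[0,\mu^{-2}]$, let $w(k,t)=e^{\sigma\cN(k)+t\mu|k|}$ and
$$
G_u(k)=\sup_t w(k,t)|\widehat u(k,t)|_k+\jp k^2\int_0^{\mu^{-2}}w(k,t)|\widehat u(k,t)|_k\,dt,\qquad [u]=\norm{G_u}_{\cA}.
$$
For initial data we use the norm $X(u_0)=\big\|e^{2\sigma\cN(k)}|\widehat u_0(k)|_k\big\|_{\cA}$. Complex fields are allowed.

\begin{Proposition}\label{prop:CK}
There are $c_*,C>0$, depending only on $\sigma$ and $J$, with the following property. If $u_0$ is smooth and $X(u_0)\le c_*$, then \eqref{NS} has a smooth solution on $[0,\mu^{-2}]$ with data $u_0$, and $[u]\le CX(u_0)$.

Suppose moreover that $u_0$ is an affine function of finitely many complex parameters $\zeta$, and that $X(u_0)\le c_*$ on the closed polydisc of radius $\rho$. Then in the open polydisc
\begin{equation}\label{taylor}
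u=\sum_\beta\zeta^\beta u^\beta,\qquad [u^\beta]\le C\rho^{-|\beta|}.
\end{equation}
\end{Proposition}
\begin{proof}
We first consider a Galerkin truncation of \eqref{FNS}. Let
$$
U(k,t)=e^{r(t)\cN(k)+t\mu|k|}|\widehat u(k,t)|_k,\qquad
X=\norm U_{\cA},\quad Y=\|\jp k^2U\|_{\cA},\quad Z=\norm{\cN U}_{\cA},
$$
where $r$ solves $r'=-KY$ with $r(0)=2\sigma$. The constant $K$ is chosen below. While $r\ge0$, the exponential weight is submultiplicative. Also $|k|^2-\mu|k|\ge\frac14\jp k^2-2\mu^2$. So Lemma \ref{lem:B} gives, for almost every $t$,
\begin{equation}\label{Uineq}
\partial_tU+\Big(\tfrac14\jp k^2+KY\cN\Big)U\le2\mu^2U+E,\qquad E=C(1+h)\,\big((\cN U)*(\jp\cdot^2U)\big).
\end{equation}
By Lemma \ref{lem:conv}, $\norm E_{\cA}\le C_1YZ$. We take the $l^2$ norm on each cell and sum over the cells. Since $\jp k$ and $\cN$ vary by bounded factors on cells, there is $c_0>0$ such that
$$
X'+c_0(Y+KYZ)\le2\mu^2X+C_1YZ .
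$$
Choose $K=2C_1/c_0$. For $t\le\mu^{-2}$, Gronwall's inequality gives
$$
X(t)+\int_0^t(Y+YZ)\,dt'\le CX(u_0).
$$
If $c_*$ is small, it follows that $r\ge2\sigma-CX(u_0)\ge\sigma$. So the truncated solution exists on $[0,\mu^{-2}]$ and the estimate holds there. Integrating \eqref{Uineq} for fixed $k$ gives $G_u(k)\le CU(k,0)+C\int E(k,t)\,dt$. Minkowski's inequality then yields $[u]\le CX(u_0)$.

This bound controls $u$ in $L^2_tL^\infty_x$ uniformly in the truncation. All Sobolev norms are then bounded, by the standard inequality $\frac d{dt}\norm u_{H^s}^2\le C_s\norm u_{L^\infty}^2\norm u_{H^s}^2$. Hence the truncated solutions converge to the unique smooth solution, which inherits the bound. Their Fourier coefficients are holomorphic in $\zeta$ and uniformly bounded, so those of the limit are holomorphic too. Now \eqref{taylor} follows from Cauchy's formula and Minkowski's inequality.
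\end{proof}

\begin{Remark}
We will use $[u]$ through the following consequences of its definition:
\begin{gather}
\|\widehat u_h(k)\|_{L^2_t}\le\gamma e^{-\sigma\cN(k)}G_u(k),\qquad
\|\widehat u_3(k)\|_{L^2_t}\le\frac{\Theta}{\jp k}e^{-\sigma\cN(k)}G_u(k),\label{use1}\\
\norm{G_u}_{l^1}\le[u],\qquad \norm{G_u}_{l^2}\le[u]/n,\label{use2}\\
|\widehat u(k,\mu^{-2})|\le(\gamma\jp k+\Theta)\,[u]\,e^{-\sigma d(k)-|k|/\mu}.\label{use3}
\end{gather}
The $l^1$ bound controls norms in $L^2_tL^\infty_x$, and the $l^2$ bound controls norms in $L^2_{t,x}$.
\end{Remark}

The next proposition is proved in Section 4. We assume it for now and deduce the main results.

\begin{Proposition}\label{prop:jet}
Let $a$ be a real trigonometric polynomial, and let $b$ be a real velocity field which is a trigonometric polynomial. There are real trigonometric polynomials $u_0^L$ and times $T_L>0$ such that the solution $u^L$ with data $u_0^L$ is smooth on $[0,T_L]$ and, as $L\to\infty$,
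$$
T_L\to0,\qquad u_0^L\to b\ \text{ in }H^{-\alpha},\qquad u^L(T_L)\to b-\PP\nabla\cdot(a^2e_3\otimes e_3)\ \text{ in every }H^s .
$$
\end{Proposition}

We use three classical facts; see \cite{RRS}. A smooth solution on a compact time interval is stable under small perturbations of its data in $H^s$, $s\ge3$. Smooth data which are small in $H^3$ have global smooth solutions. A Leray--Hopf solution agrees with the smooth solution with the same data as long as the latter exists.

\begin{proof}[Proof of Theorem \ref{thm1}]
We may assume that $f$ is a trigonometric polynomial. Then $f-g=\nabla\cdot R$ for the smooth symmetric matrix $R=\nabla\Delta^{-1}(f-g)+(\nabla\Delta^{-1}(f-g))^T$. Let $E_1,E_2,E_3$ be the standard basis. Let $\xi_1,\dots,\xi_9$ be the vectors $E_i$ and $(3E_i\pm4E_j)/5$ with $i<j$. Each of them is the vector $e_3$ of a basis as in Section 2.

Give $(3E_i\pm4E_j)/5$ the coefficient $1+2\norm R_{L^\infty}\pm\frac{25}{24}R_{ij}$, where $R_{ij}$ are the entries in the standard basis. These coefficients reproduce the off-diagonal part of $R$. So for a large constant $c$,
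$$
R+c\,\mathrm{Id}=\sum_{l=1}^9c_l\,\xi_l\otimes\xi_l
$$
with smooth positive functions $c_l$. Approximate $\sqrt{c_l}$ by trigonometric polynomials $a_l$ and put $D_l=\PP\nabla\cdot(a_l^2\xi_l\otimes\xi_l)$. We can make $f-\sum_lD_l$ as close to $g$ in $H^s$ as we wish. So it suffices to prove the theorem for all pairs $(b,\,b-D_1-\dots-D_j)$ in place of $(f,g)$, where $b$ is any trigonometric polynomial and $j\le9$.

We use induction on $j$. The case $j=1$ is Proposition \ref{prop:jet}. For the step, apply the case $j-1$ to $b-D_j$. We obtain a trigonometric polynomial $w$ with $\norm w_{H^{-\alpha}}<\varepsilon/2$ such that the solution with data $b-D_j+w$ arrives within $\varepsilon/2$ of $b-D_1-\dots-D_j$ at a time less than $\varepsilon/2$. Now apply Proposition \ref{prop:jet} to $b+w$. It gives data arbitrarily close to $b+w$ in $H^{-\alpha}$ whose solution arrives arbitrarily close to $b+w-D_j$ in $H^s$, in an arbitrarily short time. Stability completes the step.
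\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For (i), take $g=0$ in Theorem \ref{thm1} and use the small data theory.

For (ii), take $f=0$ and $g=M'\sin(x\cdot E_1)E_2$ with $M'$ large. The solution with data $g$ is $e^{-t}g$. It is large at time $T$ and small in $H^3$ at some later time. Stability and the small data theory give the claim.

For (iii), choose global smooth solutions $U_1,U_2,\dots$ whose data are dense, for the $H^3$ norm, among the data of all global smooth solutions. Let $O_{j,l}$ be the set of $f\in H^{-\alpha}$ with the following property: for some $N\ge l$, the solution $u_N$ with data $P_{\le N}f$ is smooth on $[0,l]$ and
$$
\sup_{1/l\le t\le l}\norm{u_N(t)-U_j(t)}_{H^3}<1/l .
$$
This set is open, because $P_{\le N}:H^{-\alpha}\to H^3$ is continuous. To see that it is dense, apply Theorem \ref{thm1} with $g=U_j(0)$ and a small $\varepsilon$. For $\tau\le t\le l$, the solution $u(t)$ is close to $U_j(t-\tau)$, hence to $U_j(t)$. Since $P_{\le N}u_0=u_0$ for large $N$, we get $u_0\in O_{j,l}$.

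By Baire's theorem, $\bigcap_{j,l}O_{j,l}$ is a dense $G_\delta$ set. For $f$ in this set, each $U_j$ is a subsequential limit of $(u_N)$. By stability and a diagonal argument, so is every global smooth solution. The last assertion follows by considering $0$ and the shear flows in (ii).
\end{proof}

\begin{Remark}\label{rem:random}
For comparison we recall the argument for random data; see also \cite{DC,ZF}. Let $0<\alpha<1$, and let $f^\omega$ be obtained from $f\in H^{-\alpha}$ by multiplying its coefficients in a real Fourier basis of divergence-free fields by independent standard Gaussians. Take $p=2/\alpha$ and $q<\infty$ with $2/p+3/q\le1$. By \cite[Proposition 2.5]{WW}, $e^{t\Delta}f^\omega\in L^p([0,1],L^q)$ almost surely. The fixed point argument of \cite{FJR} then bounds $u_N$ in $L^p([0,\delta],L^q)$ uniformly in $N$, for some $\delta=\delta(\omega)>0$. Since the energy does not increase, $\sup_N\norm{u_N(t)}_{L^2}<\infty$ for every $t>0$.
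\end{Remark}

\section{Construction of the Cascade}
We now prove Proposition \ref{prop:jet}. Constants may depend on $a$ and $b$, and $L$ is taken sufficiently large. Until Lemma \ref{lem:late} we work in Setting I with $\sigma=1$, on the time interval $[0,\mu^{-2}]$.

Let $k^{(j)}=\lambda_je_1$ for odd $j$ and $k^{(j)}=\lambda_je_2$ for even $j$, and put $K_j=k^{(1)}+\dots+k^{(j)}$. The cross-section of the jets is described by the real function
$$
\Phi(x)=\frac1{\#\cS}\sum_{k\in\cS}e^{ik\cdot x},\qquad \cS=\{k\in\Gamma:\ |k_1|\le\lambda_1/L,\ |k_2|\le\nu\}.
$$
The set $\cS$ has about $L^{50}n^2$ points and meets at most $CL^{50}$ cells. Hence
\begin{equation}\label{Phi}
\|\widehat\Phi\|_{l^1}=1,\qquad \norm\Phi_{L^2}=(\#\cS)^{-1/2}\sim L^{-25}/n,
\end{equation}
and every translate of $\widehat\Phi$ has $\cA$ norm at most $C$. By its definition, $\cN$ is bounded on the sets $\pm k^{(j)}+\cS$ and $\pm K_J+\cS$, and on their translates by bounded vectors.

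We first construct a planar flow $v$ which carries a scalar $\theta$ from frequency $\lambda_J$ down to frequency $\lambda_1$. Both are independent of $x_3$, and they solve
\begin{equation}\label{2D}
\partial_tv=\Delta v-\PP\nabla\cdot(v\otimes v),\qquad \partial_t\theta+v\cdot\nabla\theta=\Delta\theta .
\end{equation}

\begin{Lemma}\label{lem:2D}
There is $\epsilon>0$, independent of $L$, such that \eqref{2D} has a real smooth solution with frequencies in $\Gamma$ and data
$$
v_0=2\epsilon L\sum_{j=2}^J\nabla^\perp\big(\Phi\cos(k^{(j)}\cdot x)\big),\qquad
\theta_0=A\Phi\cos(K_J\cdot x)\ \text{ or }\ \theta_0=A\Phi\sin(K_J\cdot x),
$$
which satisfies $X(v_0)\le c_*/2$ and
\begin{equation}\label{2Dest}
\norm v_{L^2_{t,x}}\le CL\norm\Phi_{L^2},\qquad \norm\theta_{L^2_{t,x}}=1,\qquad 0<A\le C\lambda_1/\norm\Phi_{L^2}.
\end{equation}
\end{Lemma}
\begin{proof}
Let $(v,\vartheta)$ solve \eqref{2D} with the complex data
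$$
v(0)=L\sum_{j=2}^J\nabla^\perp\big(\Phi(\zeta_je^{-ik^{(j)}\cdot x}+\zeta_j'e^{ik^{(j)}\cdot x})\big),\qquad \vartheta(0)=\Phi e^{iK_J\cdot x}.
$$
For any constant $\rho$, the field $v+\rho\Theta\vartheta e_3$ solves \eqref{NS}. If $|\zeta_j|,|\zeta_j'|\le\rho$, its data have $X$ norm at most $C\rho$. Fix $\rho$ so that this is at most $c_*/2$. Then Proposition \ref{prop:CK} applies. With $\norm F_*=\sum_k\|\widehat F(k)\|_{L^2_t}$, the Taylor coefficients in $(\zeta,\zeta')$ satisfy, by \eqref{taylor}, \eqref{use1} and \eqref{use2},
\begin{equation}\label{coef}
\|v^\beta\|_*\le CL\rho^{-|\beta|},\qquad \sum_k\jp k\|\widehat{\vartheta^\beta}(k)\|_{L^2_t}\le C\rho^{-|\beta|}.
\end{equation}

\emph{The leading term.} For $S\subset\{2,\dots,J\}$, let $v^S$ and $\vartheta^S$ be the coefficients of $\prod_{j\in S}\zeta_j$. Let $J\cS$ denote the $J$-fold sumset of $\cS$. The frequencies of $\vartheta^S$ lie in $K_J-\sum_{j\in S}k^{(j)}+J\cS$. If $1\le l\le J$ and $l\notin S$, they have size at least $\lambda_l/2$. So \eqref{coef} gives
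\begin{equation}\label{thS}
\|\vartheta^S\|_*\le C/\lambda_l\qquad(l\notin S).
\end{equation}
Put $\vartheta_j=\vartheta^{\{j+1,\dots,J\}}$, so that $\vartheta_J=e^{t\Delta}\vartheta(0)$. The frequencies of $\vartheta_j$ satisfy $|k-k^{(j)}|\le C\lambda_j/L$. We claim that for $1\le j\le J$,
\begin{equation}\label{chain}
\big\|\vartheta_j-c_j\Phi^{J-j+1}e^{iK_j\cdot x-\lambda_j^2t}\big\|_*\le\frac C{L\lambda_j},\qquad c_j=\pm2^{j-J}.
\end{equation}
For $j=J$ this holds because $\|e^{-t|k|^2}-e^{-t\lambda_J^2}\|_{L^2_t}\le C/(L\lambda_J)$ on the frequencies concerned. For the same reason, $v^{\{j\}}=Le^{t\Delta}\nabla^\perp(\Phi e^{-ik^{(j)}\cdot x})$ satisfies
\begin{equation}\label{vj}
\big\|v^{\{j\}}+iL(k^{(j)})^\perp\Phi e^{-ik^{(j)}\cdot x-\lambda_j^2t}\big\|_*\le C .
\end{equation}

Assume \eqref{chain} for some $j\ge2$. The function $\vartheta_{j-1}$ vanishes at $t=0$ and solves
$$
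(\partial_t-\Delta)\vartheta_{j-1}=-\sum_{\emptyset\ne S\subset\{j,\dots,J\}}\nabla\cdot\big(v^S\,\vartheta^{\{j,\dots,J\}\setminus S}\big).
$$
Since $|k|\,\|e^{-t|k|^2}\|_{L^2_t}\le1$, a source $\nabla\cdot(FF')$ contributes at most $\norm F_*\norm{F'}_*$ to the norm $\norm\cdot_*$ of the solution. If $S\ne\{j\}$, then $S$ contains some $l>j$. By \eqref{coef} and \eqref{thS}, this term contributes at most $CL/\lambda_{j+1}=C/(L\lambda_{j-1})$.

For $S=\{j\}$ we replace both factors by the approximations in \eqref{chain} and \eqref{vj}. The error is at most $C/\lambda_j=C/(L\lambda_{j-1})$. The resulting source has the Fourier coefficients of $\Phi^{J-j+2}e^{iK_{j-1}\cdot x}$, multiplied by
$$
-Lc_j\big(k\cdot(k^{(j)})^\perp\big)e^{-2\lambda_j^2t}=\pm c_j\lambda_j^2\big(1+O(L^{-1})\big)e^{-2\lambda_j^2t},
$$
with a sign independent of $k$. Finally,
$$
\int_0^te^{-(t-t')|k|^2}\lambda_j^2e^{-2\lambda_j^2t'}dt'=\frac{\lambda_j^2}{2\lambda_j^2-|k|^2}\big(e^{-t|k|^2}-e^{-2\lambda_j^2t}\big),
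$$
which differs from $\frac12e^{-\lambda_{j-1}^2t}$ by at most $C/(L\lambda_{j-1})$ in $L^2_t$. This proves \eqref{chain} for $j-1$.

Since $\|\widehat{\Phi^J}\|_{l^1}=1$ and $\lambda_1=L^{49}\mu$, the case $j=1$ gives $\norm{\vartheta_1}_*\ge2^{-J}/\lambda_1$.

\emph{The lower bound.} Take all $\zeta_j=\zeta_j'=\epsilon\le\rho/2$, so that $v(0)=v_0$. A monomial of degree at most $J-1$ can contribute to the frequencies $\mathcal T=k^{(1)}+J\cS$ only if, for every $j\ge2$, its degree in $\zeta_j$ exceeds its degree in $\zeta_j'$ by one. This is because the $\lambda_j$ are lacunary. The only such monomial is $\zeta_2\cdots\zeta_J$. By \eqref{coef}, if $\epsilon$ is a small enough constant,
$$
\sum_{k\in\mathcal T}\|\widehat\vartheta(k)\|_{L^2_t}\ge\frac{2^{-J}\epsilon^{J-1}-C\epsilon^J}{\lambda_1}\ge\frac{c}{\lambda_1}.
$$
Since $\#\mathcal T\le C\#\cS$, the Cauchy--Schwarz inequality gives $\norm\vartheta_{L^2_{t,x}}\ge c\norm\Phi_{L^2}/\lambda_1$. As $v$ is real, the real and imaginary parts of $\vartheta$ solve the scalar equation, and one of them obeys such a bound. We let $\theta$ be that part, normalized in $L^2_{t,x}$.

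\emph{The bound on $v$.} Define $G^0$ like $G_v$, but with $w=1$. All frequencies of $v$ have $k_3=0$. So Duhamel's formula and Lemma \ref{lem:B} give
$$
G^0(k)\le C|\widehat v_0(k)|_k+C\big((\cN G^0)*G^0\big)(k).
$$
Here $\norm{\cN G^0}_{l^1}\le[v]\le C\epsilon$. For small $\epsilon$, Young's inequality yields $\norm{G^0}_{l^2}\le C\norm\Phi_{L^2}$. Hence $\norm v_{L^2_{t,x}}\le L\norm{G^0}_{l^2}\le CL\norm\Phi_{L^2}$.
\end{proof}

We can now define the data in Proposition \ref{prop:jet}:
\begin{equation}\label{data}
u_0=b+v_0+\PP(a\theta_0e_3).
\end{equation}
By \eqref{2Dest}, $\norm{\theta_0}_{L^2}\le C\lambda_1$. Recall that $\lambda_1=L^{J+51}$, $\lambda_J=L^{2J+50}$ and $\norm\Phi_{L^2}\sim L^{1175-J}$. Therefore
\begin{equation}\label{cost}
\norm{u_0-b}_{H^{-\alpha}}\le CL\lambda_J^{1-\alpha}\norm\Phi_{L^2}+C\lambda_1\lambda_J^{-\alpha}\le CL^{1201-(2\alpha-1)J},
\end{equation}
which tends to zero by \eqref{J}. The next lemma shows that the solution stays close to $v+a\theta e_3$.

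\begin{Lemma}\label{lem:3D}
The solution $u$ with data \eqref{data} is smooth on $[0,\mu^{-2}]$, and
$$
[u]\le C,\qquad \norm{u_h}_{L^2_{t,x}}\le CL^{-22}\Lambda/\mu,\qquad \norm{u_3-a\theta}_{L^2_{t,x}}\le CL^{-250}.
$$
\end{Lemma}
\begin{proof}
By \eqref{Phi} and \eqref{2Dest}, $A\le CL^{72}\mu^2/\Lambda=CL^{-328}\Theta$. The frequencies of $a\theta_0$ have size comparable to $\lambda_J$ and bounded $k_3$. Hence
$$
X(\PP(a\theta_0e_3))\le CA(\Theta^{-1}+\lambda_J^{-2})\le CL^{-328}.
$$
Also $X(b)\le Cn(\mu^{-1}+\Theta^{-1})\le C/\Lambda$. So Proposition \ref{prop:CK} applies to $v_0+\zeta(u_0-v_0)$ for $|\zeta|\le L^{300}$. It gives the existence of $u$, the bound $[u]\le C$ and, by \eqref{taylor},
$$
[u-v]\le CL^{-300}.
$$
We now use \eqref{use1} and \eqref{use2}. Note that $v_3=0$, $\partial_3v=0$, $\Theta/\mu=L^{-800}\mu$ and $\mu/n=L^{1202}$. We obtain
\begin{gather*}
\norm{u_h-v}_{L^2_tL^\infty_x}\le CL^{-299},\qquad \norm{u_h-v}_{L^2_{t,x}}\le CL^{-299}/n,\\
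\norm u_{L^2_tL^\infty_x}\le CL^{-1100}\mu,\qquad \norm{\partial_3u}_{L^2_{t,x}}\le CL^{102}.
\end{gather*}
With \eqref{Phi} and \eqref{2Dest}, this gives $\norm{u_h}_{L^2_{t,x}}\le CL^{-24}/n=CL^{-22}\Lambda/\mu$.

Let $p$ be the pressure of $u$. The difference $q=u_3-a\theta$ solves
$$
(\partial_t+u\cdot\nabla-\Delta)q=-\partial_3p-a(u_h-v)\cdot\nabla\theta-\theta\,u\cdot\nabla a+2\nabla a\cdot\nabla\theta+\theta\Delta a .
$$
We have $\norm{\partial_3p}_{L^2}\le C\norm u_{L^\infty}\norm{\partial_3u}_{L^2}$. The energy identity for $\theta$ gives $\norm{\nabla\theta}_{L^2_{t,x}}\le\norm{\theta_0}_{L^2}\le CL^{49}\mu$. So the $L^1_tL^2_x$ norms of the five terms on the right are bounded by constant multiples of
$$
L^{-998}\mu,\qquad L^{-250}\mu,\qquad L^{-1100}\mu,\qquad L^{49},\qquad \mu^{-1}.
$$
Moreover $\norm{q(0)}_{L^2}\le C+C\lambda_1\lambda_J^{-2}\le C$. Since $u$ is real and divergence-free, the energy estimate gives $\norm q_{L^\infty_tL^2_x}\le CL^{-250}\mu$. The time interval has length $\mu^{-2}$, so $\norm q_{L^2_{t,x}}\le CL^{-250}$.
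\end{proof}

At this time the stress has been produced, but it is still concentrated on the jets. We must follow the solution until the remaining small scales have decayed. Let $\mu_0=L^{J+2}$ be the value of $\mu$ in Setting I, and put
$$
\mu_i=L^{-i}\mu_0,\qquad T_i=\mu_0^{-2}+\dots+\mu_i^{-2}\qquad(0\le i\le I),
$$
where $I$ is defined by $\mu_I=\Lambda/L$. The number $I$ does not depend on $L$. We extend $\theta$ by zero for $t>T_0$.

\begin{Lemma}\label{lem:late}
For $0\le i\le I$, the solution $u$ is smooth on $[0,T_i]$. There are $C,\sigma_i>0$, independent of $L$, such that
\begin{gather}
\norm{u_h}_{L^2([0,T_i]\times\T^3)}\le CL^{-22}\Lambda/\mu_i,\qquad \norm{u_3-a\theta}_{L^2([0,T_i]\times\T^3)}\le CL^{-14},\label{ind1}\\
|\widehat u(k,T_i)|\le L^Ce^{-\sigma_i(d(k)+|k|/\mu_i)}.\label{ind2}
\end{gather}
\end{Lemma}
\begin{proof}
The case $i=0$ follows from Lemma \ref{lem:3D} and \eqref{use3}. Assume the statement for some $i<I$. We use Setting II with $\mu=\mu_{i+1}$, in which $\mu/\Lambda\le n\le L\mu/\Lambda$. Let $\eta=\norm{u_h}_{L^2([0,T_i]\times\T^3)}$. By \eqref{ind1}, $n\eta\le CL^{-22}$ and $\norm{u_3}_{L^2([0,T_i]\times\T^3)}\le C$. We will show that $X(u(T_i))\le CL^{-24}$ for a suitable $\sigma$.

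Let
$$
\mathcal Z=\{k:\ d(k)\le C_*\log L,\ |k|\le L\mu_i\}.
$$
By \eqref{ind2}, we can fix $C_*$ so large that the frequencies outside $\mathcal Z$ contribute at most $L^{-100}$ to $X(u(T_i))$ whenever $\sigma\le\sigma_i/4$. We then fix such a $\sigma\in(0,1]$, so small that $e^{2\sigma\cN}\le CL^{1/2}$ on $\mathcal Z$. The set $\mathcal Z$ meets at most $CL^4(\log L)^3$ cells.

On $\mathcal Z$ we have $\widehat u_0=\widehat b$, $|k|\le L^2\mu$ and $|k_3|\le C\log L$. We apply Duhamel's formula on $[0,T_i]$, with the bound
$$
\int_0^{T_i}|\widehat{u_ju_l}(k)|\,dt\le\norm{u_j}_{L^2_{t,x}}\norm{u_l}_{L^2_{t,x}}.
$$
The horizontal part of the Leray projection of a vector $V$ at frequency $k$ is at most $|V_h|+|k_3||V_3|/|k|$. Hence, for $0\neq k\in\mathcal Z$,
\begin{align*}
|\widehat u_h(k,T_i)|&\le|\widehat b(k)|+C\big(L^2\mu\eta^2+|k_3|\eta+k_3^2/|k|\big),\\
|\widehat u_3(k,T_i)|&\le|\widehat b(k)|+C\big(L^2\mu\eta+|k_3|\big).
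\end{align*}
Let $Q$ be a cell. By \eqref{logsum}, the $l^2$ norm of $k_3^2/|k|$ on $Q\cap\mathcal Z$ is at most $C\log L$. Using $n/\mu\le L/\Lambda$ and $n/\Theta\le L^{-9}/\mu$, we find
\begin{align*}
\frac n\mu\norm{\widehat u_h(T_i)}_{l^2(Q\cap\mathcal Z)}&\le CL^2(n\eta)^2+C\frac n\mu(1+n\eta)\log L\le CL^{-42},\\
\frac n\Theta\norm{\widehat u_3(T_i)}_{l^2(Q\cap\mathcal Z)}&\le CL^{-9}\Big(L^2n\eta+\frac n\mu\log L\Big)\le CL^{-29}.
\end{align*}
Summing over the cells gives $X(u(T_i))\le CL^{-24}$.

Proposition \ref{prop:CK} now extends $u$ to $[T_i,T_{i+1}]$, with $[u]\le CL^{-24}$ on this interval. By \eqref{use1} and \eqref{use2}, on this interval
$$
\norm{u_h}_{L^2_{t,x}}\le\frac{[u]}n\le CL^{-24}\frac{\Lambda}{\mu},\qquad
\norm{u_3}_{L^2_{t,x}}\le\frac{\Theta[u]}{\mu n}\le CL^{-14}.
$$
This gives \eqref{ind1} for $i+1$, and \eqref{use3} gives \eqref{ind2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:jet}]
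We take the data \eqref{data} and $T=T_I\le2L^2\Lambda^{-2}$. In view of \eqref{cost}, it remains to find the limit of $u(T)$.

Consider first $|k|>(\log L)^2$. If $|k|\le\Lambda/2$, then $d(k)=|k|$. Otherwise $|k|/\mu_I\ge L/2$. So by \eqref{ind2}, this part of $u(T)$ tends to zero in every $H^s$.

Now let $|k|\le(\log L)^2$. By \eqref{ind1} with $i=I$,
$$
\int_0^T\norm{u\otimes u-a^2\theta^2e_3\otimes e_3}_{L^1}dt\le CL^{-14}.
$$
The function $\int_0^T\theta^2dt$ has mean $1$, and all its other frequencies lie in $\Gamma\setminus\{0\}$. So $a^2\int_0^T\theta^2dt$ and $a^2$ have the same Fourier coefficient at $k$. Moreover $\widehat u_0(k)=\widehat b(k)$, and $e^{-t|k|^2}=1+O(L^{-14})$ for $t\le T$. By Duhamel's formula, $\widehat u(k,T)$ differs by at most $CL^{-14}(\log L)^2$ from the Fourier coefficient of
$$
b-\PP\nabla\cdot(a^2e_3\otimes e_3).
$$
This field is a fixed trigonometric polynomial, and there are at most $C(\log L)^6$ frequencies under consideration. Hence $u(T)$ converges to it in every $H^s$.
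\end{proof}

\end{document}
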